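# On the generation of groups of rational points

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Let $G$ be a connected affine algebraic group defined over a finite field $\mathbf F_q$ of characteristic $p$. Much is known about $G(\mathbf F_q)$ through the geometry of $G$. For reductive $G$, its irreducible characters and its almost characters are parametrized in terms of the dual group and are related by a nonabelian Fourier transform, see [L]. But a finite linear group is usually given by generators, and to use such results one must first know that it is a group of rational points. We prove a criterion for this which involves only the degrees of the generators. (The comparison with character sheaves proposed in [L] is not discussed here.)

Here is a special case. If $g\in GL_n(\mathbf F_p)$ and $(g-1)^{d+1}=0$ with $d<p$, set $g^x=\sum_{j=0}^d\binom xj(g-1)^j$.

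(a) *Let $g_1,\dots,g_r\in GL_n(\mathbf F_p)$ satisfy $(g_i-1)^{d+1}=0$, and assume that $p\ge4d^2+2$. Let $G$ be the algebraic group generated by the one-parameter subgroups $x\mapsto g_i^x$. There is an isogeny $\pi:\tilde G\to G$ over $\mathbf F_p$ such that $\langle g_1,\dots,g_r\rangle=\pi(\tilde G(\mathbf F_p))$.*

There is no condition on $n$, on $r$ or on the unipotent radical of $G$. In 5.1 we extend (a) to the units of any finite ring of $p$-power order, for example to $GL_n(\mathbf Z/p^m)$.

**0.2.** We now state the general result. Let $\mathbf k$ be an algebraic closure of $\mathbf F_q$. Let $B$ be a finite dimensional associative $\mathbf F_q$-algebra with $1$, let $H$ be the algebraic group of units of $B\otimes\mathbf k$, and let $F$ be its Frobenius map. The basic example is $H=GL_n$.

An *arc* is a morphism $f:X\to H$, where $X$ is a smooth connected affine curve with a base point $o$ such that $f(o)=1$. Let $\bar X$ be the smooth completion of $X$, of genus $g_X$, and let $\partial X=\bar X-X$. For $s\in\partial X$, let $a_s$ be the order of the pole at $s$ of $\operatorname{Ad}f:X\to\operatorname{End}(B\otimes\mathbf k)$. Let $\delta_s$ be the sum of the orders of the poles at $s$ of $x\mapsto f(x)$ and $x\mapsto f(x)^{-1}$. Then $0\le a_s\le\delta_s$. We set
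$$a(f)=\sum_{s\in\partial X}a_s,\qquad c(f)=4g_X+\sum_{s\in\partial X}(\delta_s+1),$$
and we call $a(f)$ the *height* of $f$. Let $M(f)\subset H^F$ be the monodromy group of the covering of $X$ defined by the equation $g^{-1}F(g)=f(x)$, see 2.1.

**Theorem.** *Let $f_i:X_i\to H$ $(1\le i\le r)$ be arcs of height $\le a$, and assume that*
$$q\ge a^2+2.$$
*Let $G$ be the smallest $F$-stable closed subgroup of $H$ containing their images. Then $G$ is connected, and there is an isogeny $\pi:\tilde G\to G$ over $\mathbf F_q$ with the following properties.*

(a) *The groups $M(f_i)$ generate $\pi(\tilde G^F)$.*

(b) *Assume that each $f_i$ is defined over $\mathbf F_q$, and either is a homomorphism of algebraic groups or satisfies $c(f_i)\le\sqrt q$. Then the sets $f_i(X_i^F)$ generate $\pi(\tilde G^F)$.*

The subgroup $\pi(\tilde G^F)$ is normal in $G^F$ with abelian quotient. It equals $G^F$ if $G$ is semisimple and simply connected. In (b), the same isogeny serves for all finite extensions of $\mathbf F_q$. Since $x\mapsto g_i^x$ has height $\le2d$, (b) contains 0.1(a).

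The bound on $q$ is sharp in the following sense. The theorem fails for $q=a^2$ whenever $a$ is a prime power, and it fails for $q=a^2+1$ when $a=2$ (see §6). We do not claim that the bound in the special case 0.1(a) is optimal.

**0.3.** The closest earlier result is due to Nori [N2, Theorem B]. If $p$ is large in terms of $n$, a subgroup of $GL_n(\mathbf F_p)$ generated by elements of order $p$ is of the form $G(\mathbf F_p)^+$, where $G$ is connected and $+$ denotes the subgroup generated by the elements of order $p$. The bound on $p$ was made effective in [SV]. Guralnick [Gu] obtained a bound linear in $n$ for groups with no nontrivial normal $p$-subgroup, using the classification of finite simple groups. The structure theorem of Larsen and Pink [LP] and the results over $\mathbf Z_p$ of Finis and Lapid [FL] also involve constants depending on the ambient group. When $n$ is unrestricted, the isogeny in 0.1(a) cannot be replaced by the operation $+$, see 6.3.

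A model for results independent of $n$ is Thompson's classification of quadratic pairs [T], which concerns irreducible groups with $d=1$ and $p\ge5$. The coverings in 0.2 were used to realize particular groups of Lie type as Galois groups in [N3], [M], [AM]. The inclusion $M(f_i)\subset G^F$ is the upper bound of [M]. Statement 0.2(a) says that for small height this bound is attained, up to isogeny.

Our proof uses no structure theory of finite groups. We deduce a Lefschetz theorem for the Lang covering from the Hodge index theorem. For earlier Lefschetz theorems obtained from the index theorem, see [N1], [Bo]. The key point is in 2.3. Over a product of two arcs, the Lang covering is constant on a neighbourhood of each axis, and the Frobenius map makes one of these neighbourhoods much wider than the other. Section 4 adapts the proof of Weil's bound by intersection theory on $\bar X\times\bar X$, see [Ha, Ex. V.1.10].

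**0.4. Notation.** Varieties are over $\mathbf k$ unless another field is specified. Fundamental groups are étale and are taken at the base points. An *isogeny* is a finite étale surjective homomorphism of connected algebraic groups; its kernel is central. An arc defined over $\mathbf F_q$ is understood to have a rational base point.

For a commutative $\mathbf F_q$-algebra $R$ we set $B_R=B\otimes R$, and $F$ acts on $B_R$ by $b\otimes y\mapsto b\otimes y^q$. If $t$ is a local parameter at a point of a curve, the order of the pole of a nonzero vector $v$ of rational functions is the least $m\in\mathbf Z$ such that $t^mv$ is regular at that point.

## 1. A connectedness criterion

**1.1.** Let $Y$ be an irreducible normal projective surface over an algebraically closed field. Let $U\subset Y$ be a smooth dense open subset and let $S\to U$ be a finite étale covering. Let $C\subset Y$ be a nonempty closed curve each of whose irreducible components meets $U$.

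For $y\in C-U$, let $R_y$ be the completed local ring of $Y$ at $y$, and set
$$S_y=S\times_Y\operatorname{Spec}R_y,\qquad S'_y=S_y\times_YC.$$
We call $y$ *good* if every open and closed subset of $S'_y$ is the intersection of $S'_y$ with an open and closed subset of $S_y$.

(a) *Assume that all points of $C-U$ are good, and that $C$ is the support of an effective Cartier divisor $E$ having positive degree on each irreducible component of $C$. Then $\pi_0(S|_{C\cap U})\to\pi_0(S)$ is bijective.*

The hypotheses hold for each connected component of $S$, so we may assume that $S$ is connected. Suppose that $S|_{C\cap U}$ is the disjoint union of two nonempty closed subsets $T_1,T_2$. Let $\nu:\bar S\to Y$ be the normalization of $Y$ in $S$. The set $\nu^{-1}(C)$ is the support of $\nu^*E$, so it has pure dimension $1$. Since $\nu$ is finite, it follows that $\nu^{-1}(C)=\bar T_1\cup\bar T_2$.

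We claim that $\bar T_1\cap\bar T_2=\emptyset$. A point $\bar y$ of the intersection would lie over some $y\in C-U$. The completed local ring $\mathcal O$ of the normal surface $\bar S$ at $\bar y$ is a domain. Hence $S\times_{\bar S}\operatorname{Spec}\mathcal O$ is a connected subset of $S_y$. By faithful flatness of completion, it contains points over $T_1$ and points over $T_2$. Thus the inverse image of $T_1$ in $S'_y$ does not extend to an open and closed subset of $S_y$. This is impossible, since $y$ is good.

Therefore $\nu^*E=E_1+E_2$, where $E_1,E_2$ are nonzero effective Cartier divisors with disjoint supports. We have $E_1\cdot E_2=0$, and $E_i^2=E_i\cdot\nu^*E>0$ by the projection formula. On a resolution of $\bar S$, these divisors span a plane on which the intersection form is positive definite. This contradicts the Hodge index theorem [Ha, V.1.9], and (a) follows.

## 2. The Lang covering

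**2.1.** For an $\mathbf F_q$-scheme $Z$ and $\Phi\in H(Z)$, we set
$$S(\Phi)=\{(z,g);\ g^{-1}F(g)=\Phi(z)\}.$$
By Lang's theorem this is a finite étale covering of $Z$, and it is a torsor for the left action of $H^F$. For $c\in H(Z)$, the map $(z,g)\mapsto(z,gc(z))$ is an isomorphism
$$S(\Phi)\xrightarrow{\sim}S(c^{-1}\Phi F(c)).\tag{a}$$

Let $Z$ be a connected variety with a base point $o$ such that $\Phi(o)=1$. The fibre of $S(\Phi)$ over $o$ is $H^F$. We define $M(\Phi)\subset H^F$ as the stabilizer of the component containing $(o,1)$. This is the image of the composition $\pi_1(Z)\to\pi_1(H)\to H^F$.

(b) *If $G'$ is a connected algebraic group and $\rho:G'\to H$ is a homomorphism, both defined over $\mathbf F_q$, then $M(\rho)=\rho(G'^F)$.*

Indeed, $g\mapsto(g^{-1}F(g),\rho(g))$ maps the Lang covering of $G'$ onto a connected component of $S(\rho)$.

**2.2.** Let $K\supset\mathbf k$ be an algebraically closed field. Let $K[[t]]\to R$ be a local homomorphism to a complete noetherian local ring with maximal ideal $\mathfrak m$. Let $A\in H(K((t)))$, and let $\alpha\ge0$ be an integer such that $\theta=t^\alpha\operatorname{Ad}(A)$ preserves $B_{K[[t]]}$. We use the customary method of successive approximation for Frobenius equations.

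(a) *Let $w,z\in\mathfrak m$ satisfy $w^{q-1}=t^\alpha z$, and let $e\in1+wB_R$. There exists $c\in1+wB_R$ such that $c^{-1}AF(c)=eA$ in $H(R[1/t])$.*

The equation can be written as $c=\operatorname{Ad}(A)(F(c))e^{-1}$. Put $c=1+wb$ and $e^{-1}=1+wb_0$. Since $w^q=wt^\alpha z$, we have $\operatorname{Ad}(A)(F(c))=1+wz\,\theta(F(b))$. It is therefore enough to solve
$$b=z\,\theta(F(b))e^{-1}+b_0\tag{b}$$
in $B_R$. The right hand side is a contraction for the $\mathfrak m$-adic topology, so a solution exists.

(c) *In the situation of* (a), *let $R\to K[[t]]$ be a homomorphism of $K[[t]]$-algebras which sends $w$ to $0$. Then every open and closed subset of $S(eA)|_{\operatorname{Spec}K((t))}$ extends to an open and closed subset of $S(eA)$.*

Indeed, by (a) and 2.1(a), the covering $S(eA)$ of $\operatorname{Spec}R[1/t]$ is the pullback of the covering $S(A)$ of $\operatorname{Spec}K((t))$. This identification is the identity over the section $\operatorname{Spec}K((t))\to\operatorname{Spec}R[1/t]$, since $c$ maps to $1$.

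**2.3.** Let $f:X\to H$ and $f':X'\to H$ be arcs with base points $o,o'$. In this subsection we extend scalars to $K$. Let $h\in H(K)$, and define $\Phi$ on $U=X\times X'$ by
$$\Phi(x,x')=f(x)f'(x')h.$$
Let $U_0=(X\times\{o'\})\cup(\{o\}\times X')$.

(a) *If $q\,a(f)a(f')<(q-1)^2$, then $\pi_0(S(\Phi)|_{U_0})\to\pi_0(S(\Phi))$ is bijective.*

We construct a surface to which 1.1 applies. Consider the points $(s,o')$, $s\in\partial X$, and $(o,s')$, $s'\in\partial X'$. At each of them we use coordinates $t,u$, where $t$ is a local parameter at $s$ (resp. $s'$) and $u$ is a local parameter at $o'$ (resp. $o$). Let $J$ be the ideal sheaf on $\bar X\times\bar X'$ with stalks
$$(t^{qa_s},u^{q-1})\ \text{ at }(s,o'),\qquad(t^{a_{s'}},u^{q-1})\ \text{ at }(o,s'),$$
and which is the unit ideal elsewhere. Let $Y$ be the normalization of the blow-up of $J$; it contains $U$. Let $C_1\cong\bar X$ and $C_2\cong\bar X'$ be the closures in $Y$ of the two components of $U_0$, and let $C=C_1\cup C_2$.

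Write one of the stalks above as $(t^m,u^{q-1})$. On the chart of the blow-up where $t^m$ generates $J$, the function $z=u^{q-1}/t^m$ is regular, and its zero set is exactly the strict transform of $u=0$. On the other chart, $u^{q-1}$ generates $J$. Since normalization is finite, it follows that $D_i=(q-1)C_i$ is a Cartier divisor on $Y$. It equals $q-1$ times the pullback of the corresponding axis, minus the part of the divisor of $J$ lying over that axis.

Each axis has self-intersection $0$ in $\bar X\times\bar X'$, and $J$ restricts to $(t^m)$ on it. Hence
$$D_1\cdot C_1=-q\,a(f),\qquad D_2\cdot C_2=-a(f'),\qquad D_1\cdot C_2=D_2\cdot C_1=q-1.$$
By hypothesis there are positive integers $\lambda_1,\lambda_2$ such that
$$\lambda_2(q-1)>\lambda_1q\,a(f),\qquad\lambda_1(q-1)>\lambda_2a(f').$$
Then $E=\lambda_1D_1+\lambda_2D_2$ has positive degree on $C_1$ and on $C_2$.

It remains to check that each $y\in C-U$ is good. Let $R=R_y$. The inverse image of $U$ in $\operatorname{Spec}R$ is $\operatorname{Spec}R[1/t]$. Restriction to $C$ is a homomorphism $R\to K[[t]]$ which sends $z$ to $0$.

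Assume that $y$ lies over $(s,o')$. The rational function $w=u/t^{a_s}$ satisfies $w^{q-1}=t^{a_s}z$. By normality it is regular at $y$, and it vanishes on $C_1$. We have $\Phi=eA$, where
$$A=f(x)h,\qquad e=\operatorname{Ad}(f(x))(f'(x')).$$
Since $f'(x')\in1+uB_R$, we have $e\in1+wB_R$. Since $h$ is constant, $t^{a_s}\operatorname{Ad}(A)$ preserves $B_{K[[t]]}$. Thus $y$ is good by 2.2(c).

Assume that $y$ lies over $(o,s')$. We take $w=u$, so that $w^{q-1}=t^{a_{s'}}z$. We have $\Phi=eA$, where $A=f'(x')h$ and $e=f(x)\in1+wB_R$. Again $y$ is good by 2.2(c).

Now (a) follows from 1.1(a).

**2.4.** The condition in 2.3(a) does not involve $h$. This allows us to treat products of any length.

(a) *Let $f_1,\dots,f_m$ be arcs of height $\le a$, not necessarily distinct, and assume that $q\ge a^2+2$. Define $\Phi$ on $P=X_1\times\dots\times X_m$ by $\Phi(x_1,\dots,x_m)=f_1(x_1)\cdots f_m(x_m)$. Then $M(\Phi)$ is generated by $M(f_1),\dots,M(f_m)$.*

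Let $\Gamma$ be the group generated by the $M(f_i)$, and let $S=S(\Phi)$. Restriction to the axes gives $\Gamma\subset M(\Phi)$. For the opposite inclusion, it is enough to find an open and closed subset of $S$ whose fibre over the base point is $\Gamma$. We argue by induction on $m$, the case $m=1$ being trivial.

Let $Z=X_3\times\dots\times X_m$ (a point if $m=2$). For $i=1,2$, let $P_i\subset P$ be the subvariety where $x_i$ is the base point. By the induction hypothesis, the $\Gamma$-translates of the base component of $S|_{P_i}$ form an open and closed subset $T_i$ with fibre $\Gamma$. The sets $T_1,T_2$ agree over $P_1\cap P_2$, since that variety is connected. Hence $T'=T_1\cup T_2$ is open and closed in $S|_{P_1\cup P_2}$.

Let $K$ be an algebraic closure of $\mathbf k(Z)$. On the geometric generic fibre of $P\to Z$, the map $\Phi$ has the form considered in 2.3, and
$$qa^2\le q(q-2)<(q-1)^2.$$
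Hence $T'_K$ extends uniquely to an open and closed subset of $S_K$. By uniqueness, this extension is invariant under $\operatorname{Aut}(K/\mathbf k(Z))$, so it descends to the generic fibre of $S\to Z$. Since $S$ is smooth and its components dominate $Z$, it comes from an open and closed subset $T$ of $S$.

Every connected component of $S|_{P_1\cup P_2}$ dominates $Z$, so $T$ restricts to $T'$. Thus the fibre of $T$ over the base point is $\Gamma$, and (a) is proved.

## 3. The isogeny

**3.1.** The Künneth formula for $\pi_1$ fails for affine varieties in characteristic $p$. The following substitute will be sufficient.

(a) *Let $P,Q,Z$ be smooth connected varieties. If $P\to Q$ is dominant and surjective on $\pi_1$, then $P\times Z\to Q\times Z$ is surjective on $\pi_1$.*

Let $S\to Q\times Z$ be a connected finite étale covering. Let $\Sigma$ be the set of connected components of the geometric generic fibre of $S\to Q$. The absolute Galois group of $\mathbf k(Q)$ acts transitively on $\Sigma$.

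Fix $z_0\in Z$. Every member of $\Sigma$ meets the fibre over $z_0$. Hence $\Sigma$ is a quotient of the geometric generic fibre of the finite étale covering $S|_{Q\times\{z_0\}}$, and the Galois action on $\Sigma$ factors through $\pi_1(Q)$.

The absolute Galois group of $\mathbf k(P)$ surjects onto $\pi_1(P)$, hence onto $\pi_1(Q)$. So it also acts transitively on $\Sigma$. Thus the pullback of $S$ to $P\times Z$ is connected, which proves (a).

**3.2.** Let $f_1,\dots,f_r$ and $G$ be as in 0.2.

For an arc $f$, let $f^{(q)}:X^{(q)}\to H$ be its conjugate under the $q$-th power automorphism of $\mathbf k$. It has the same height as $f$. The Frobenius maps $X\to X^{(q)}$ and $H\to H$ define a homeomorphism $S(f)\to S(f^{(q)})$ which is the identity on the base fibre. Hence $M(f^{(q)})=M(f)$.

An arc has only finitely many conjugates, and their images lie in any $F$-stable closed subgroup containing its image. We may therefore assume that our family is stable under conjugation. Then $G$ is the closed subgroup generated by the $f_i(X_i)$.

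For a word $\mathbf i=(i_1,\dots,i_m)$, let
$$f_{\mathbf i}:X_{\mathbf i}=X_{i_1}\times\dots\times X_{i_m}\to G$$
be the product map. Choose a word for which the closure of the image has maximal dimension. This closure is irreducible, contains the image of every $f_{\mathbf j}$, and is stable under multiplication. Hence it is a subgroup, and it equals $G$. Thus $G$ is connected and some $f_{\mathbf i}$ is dominant.

Let $\Pi_{\mathbf i}$ be the image of $\pi_1(X_{\mathbf i})$ in $\pi_1(G)$. Both $\Pi_{\mathbf i}$ and $\Pi_{\mathbf j}$ are contained in $\Pi_{\mathbf{ij}}$. If $f_{\mathbf i}$ is dominant, then $\Pi_{\mathbf i}$ is open, because the algebraic closure of $\mathbf k(G)$ in $\mathbf k(X_{\mathbf i})$ is finite over $\mathbf k(G)$.

Among the words containing every letter and having $f_{\mathbf i}$ dominant, fix one for which $\Pi=\Pi_{\mathbf i}$ has minimal index. Then $\Pi$ contains every $\Pi_{\mathbf j}$. In particular it is stable under $\operatorname{Gal}(\mathbf k/\mathbf F_q)$. So $\Pi$ defines a connected finite étale covering $\pi:\tilde G\to G$ over $\mathbf F_q$, with a rational base point over $1$.

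(a) *The variety $\tilde G$ has a group structure over $\mathbf F_q$ for which $\pi$ is an isogeny. Each $f_i$ lifts to a pointed morphism $X_i\to\tilde G$, which is defined over $\mathbf F_q$ if $f_i$ is.*

The map $f_{\mathbf i}$ lifts to a dominant map $\varphi:X_{\mathbf i}\to\tilde G$ which is surjective on $\pi_1$. Applying 3.1(a) twice, we see that $\varphi\times\varphi$ is surjective on $\pi_1$. Hence $(x,y)\mapsto\pi(x)\pi(y)$ sends $\pi_1(\tilde G\times\tilde G)$ onto $\Pi_{\mathbf{ii}}=\Pi$. It therefore lifts to a pointed morphism $\tilde G\times\tilde G\to\tilde G$.

By uniqueness of pointed liftings, this multiplication is associative, has the base point as unit, and is defined over $\mathbf F_q$. The map $(x,y)\mapsto(x,xy)$ on $\tilde G\times\tilde G$ covers an automorphism of $G\times G$. It is thus a morphism between connected coverings of the same degree, hence an isomorphism. This gives the inverse.

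Finally, $f_i$ lifts because the image of $\pi_1(X_i)$ lies in $\Pi$. The rationality of the lifting follows from its uniqueness.

**3.3.** We prove 0.2(a). The maps $\pi$ and $f_{\mathbf i}$ have the same image on fundamental groups. By 2.1(b) and 2.4(a), we obtain
$$\pi(\tilde G^F)=M(\pi)=M(f_{\mathbf i})=\langle M(f_1),\dots,M(f_r)\rangle.$$

Let $D=\ker\pi$. The map $\pi(x)\mapsto x^{-1}F(x)$ is a homomorphism from $G^F$ to the abelian group $D/(F-1)D$, with kernel $\pi(\tilde G^F)$. This justifies the assertion of normality in 0.2. If the $f_i$ are defined over $\mathbf F_q$, no conjugates need to be added in 3.2, so $G$ and $\pi$ are unchanged when $\mathbf F_q$ is enlarged.

The condition $f(o)=1$ does not restrict the coverings to which 0.2(a) applies. For any morphism $f:X\to H$, choose $h\in H$ with $h^{-1}F(h)=f(o)$. Then $hfF(h)^{-1}$ is an arc with the same height and, by 2.1(a), an isomorphic covering.

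## 4. Rational points

**4.1.** Let $f:X\to H$ be an arc defined over $\mathbf F_q$. Set
$$N=|X^F|,\qquad\kappa=2g_X-2+\sum_{s\in\partial X}(\delta_s+1).$$

(a) *If $N>\kappa\sqrt q$, then $M(f)$ is contained in the group generated by $f(X^F)$.*

We apply 1.1 to $U=X\times X$ and $S=S(\Phi)$, where $\Phi(x,x')=f(x)^{-1}f(x')$.

In $\bar X\times\bar X$, let $\Delta$ be the diagonal and let $\Delta'=\{(x,F(x))\}$. Their self-intersections are $2-2g_X$ and $q(2-2g_X)$. They meet transversally at the points $(x,x)$, $x\in\bar X^F$.

For each $s\in\partial X$ we make $\delta_s+1$ successive blow-ups, starting at $(s,s)$ and following the strict transform of $\Delta$. We also make $q(\delta_s+1)$ successive blow-ups, starting at $(s,F(s))$ and following the strict transform of $\Delta'$. If $F(s)=s$, the first blow-up is common to the two sequences, and it separates the two curves.

Let $Y$ be the resulting surface, and let $C_1,C_2$ be the strict transforms of $\Delta,\Delta'$. Then
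$$C_1^2=-\kappa,\qquad C_2^2=-q\kappa,\qquad C_1\cdot C_2=N.$$
If $\lambda_1,\lambda_2$ are positive integers with $\lambda_1/\lambda_2$ close enough to $\sqrt q$, then $\lambda_1C_1+\lambda_2C_2$ has positive degree on $C_1$ and on $C_2$.

Let $y\in(C_1\cup C_2)-U$ lie over $(s,s')$. Let $t,t'$ be local parameters at $s,s'$, and let $\delta=\delta_s=\delta_{s'}$. The curve $\Delta$ or $\Delta'$ whose transform contains $y$ has an equation $t'=\tau$, where $\tau\in\mathbf k[[t]]$ has order $1$ or $q$ respectively. By construction,
$$R=R_y=\mathbf k[[t,z]],\qquad t'=\tau(1+\tau^\delta z).$$
Let $\hat f(t')$ be the Laurent expansion of $f$ at $s'$, and let $m$ be the order of its pole. Then
$$\hat f(t')-\hat f(\tau)\in\tau^{\delta-m}zB_R,\qquad\hat f(\tau)^{-1}\in\tau^{m-\delta}B_R.$$
Hence both $\hat f(\tau)^{-1}\hat f(t')$ and $\hat f(t')\hat f(\tau)^{-1}$ lie in $1+zB_R\subset H(R)$.

If $y\in C_1$, the first of these elements is $\Phi$. If $y\in C_2$, the second is $c^{-1}\Phi F(c)$ with $c=f(x)^{-1}$. In both cases $S_y$ extends to a finite étale covering of $\operatorname{Spec}R$, which is necessarily trivial. Thus $y$ is good. By 1.1(a), each connected component of $S$ has connected restriction to $(\Delta\cup\Delta')\cap U$.

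The restriction of $S$ to this curve is the union of the connected curves
$$\sigma_\gamma=\{(x,x,\gamma);\ x\in X\},\qquad\sigma'_\gamma=\{(x,F(x),\gamma f(x));\ x\in X\}\qquad(\gamma\in H^F).$$
Distinct curves of the same kind are disjoint. The curve $\sigma_\gamma$ meets $\sigma'_{\gamma'}$ exactly when $\gamma=\gamma'f(x)$ for some $x\in X^F$. Hence, if $\sigma_\gamma$ and $\sigma_1$ lie in the same component of $S$, then $\gamma\in\langle f(X^F)\rangle$. That is, $M(\Phi)\subset\langle f(X^F)\rangle$.

Restriction to $\{o\}\times X$ gives $M(f)\subset M(\Phi)$, and (a) follows.

**4.2.** We prove 0.2(b). Let $f$ be one of the $f_i$. If $f$ is a homomorphism, then $M(f)=f(X^F)$ by 2.1(b). If $c(f)\le\sqrt q$, then $|\partial X|\le\sqrt q$, and Weil's bound gives
$$N\ge q+1-2g_X\sqrt q-|\partial X|\ge(\kappa+2)\sqrt q+1-|\partial X|>\kappa\sqrt q.$$
So 4.1(a) applies. In both cases $M(f)\subset\langle f(X^F)\rangle$.

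On the other hand, $f(X^F)\subset\pi(\tilde G^F)$ by 3.2(a). Together with 0.2(a), these inclusions give 0.2(b). This completes the proof of the theorem.

## 5. Applications

**5.1.** Let $\Lambda$ be a finite ring with $p^m\Lambda=0$, and let $q=p$. For a perfect $\mathbf F_p$-algebra $R$, set $\Lambda_R=\Lambda\otimes W(R)$. Here $W(R)$ is the ring of Witt vectors, on which $F$ acts by the Witt vector Frobenius. We write $[x]$ for the Teichmüller lifting of $x\in R$.

The additive group of $\Lambda_R$ is a product of groups of truncated Witt vectors. So $R\mapsto\Lambda_R^\times$ is represented by an affine open subset of the perfection of an affine space. A finitely generated Hopf subalgebra containing the coordinates and the inverse of an equation of the complement defines a connected algebraic group $H$ over $\mathbf F_p$ with this perfection. In particular $H^F=\Lambda^\times$.

(a) *Let $g_1,\dots,g_r\in\Lambda$ satisfy $(g_i-1)^{d+1}=0$, and assume that $p\ge4d^2+2$. Let $G\subset H$ be generated by the elements $g_i^{[x]}$, $x\in\mathbf k$. There is an isogeny $\pi:\tilde G\to G$ over $\mathbf F_p$ such that $\langle g_1,\dots,g_r\rangle=\pi(\tilde G^F)$.*

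Here $g^\xi$ is defined for Witt vectors $\xi$ by the formula in 0.1. The map $x\mapsto g_i^{[x]}$ is an arc $f_i$ over $\mathbf F_p$, with source $\operatorname{Spec}\mathbf k[x^{1/p^j}]$ for some $j$.

We check that the conclusion of 2.3(a) holds for any two of these arcs. Finite étale coverings and their connected components are unchanged by perfection. So we may work on $\mathbf P^1\times\mathbf P^1$ with coordinates $x,x'$, using the integer $2d$ in place of $a_s$ and $a_{s'}$. We may also replace each $R=R_y$ by its perfection $R'$.

The operator $\operatorname{Ad}(g_i^{[x]})$ is a polynomial of degree $\le2d$ in $[x]$, and $g_i^{[x]}-1$ is divisible by $[x]$. Hence the computations in 2.2 and 2.3 remain valid with $\Lambda_{R'},[t],[u],[w],[z]$ in place of $B_R,t,u,w,z$, provided that we can solve 2.2(b). Thus we need the surjectivity of the additive map
$$\Lambda_{R'}\to\Lambda_{R'},\qquad b\mapsto b-[z]\theta(F(b))e^{-1}.$$
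Since $p$ is nilpotent, it is enough to prove this on $\Lambda_{R'}/p=(\Lambda/p)\otimes R'$. There, the finitely many coefficients of a given equation lie in a complete local ring $R^{1/p^j}$ for some $j$, and the contraction argument of 2.2 applies.

In 2.4 and §3, the bound on heights is used only through 2.3(a). Hence the groups $M(f_i)$ generate $\pi(\tilde G^F)$, and $g_i=f_i(1)\in\pi(\tilde G^F)$.

Finally, after perfection, $f_i$ factors through the homomorphism $\xi\mapsto g_i^\xi$ from the connected group $W_m$, and $W_m^F=\mathbf Z/p^m$. By 2.1(b) we have $M(f_i)\subset\langle g_i\rangle$. This proves (a).

**5.2.** Let $\Gamma=\pi(\tilde G^F)$ be one of the groups in 0.2 or 5.1. Let $\mathcal G$ be the quotient of $\tilde G$ by its unipotent radical $\mathcal U$. By Lang's theorem, $\tilde G^F\to\mathcal G^F$ is surjective. Moreover $\pi(\mathcal U^F)$ is a normal $p$-subgroup of $\Gamma$. We obtain:

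(a) *If $\Gamma$ has no nontrivial normal $p$-subgroup, then $\Gamma\cong\mathcal G^F/Z$, where $\mathcal G$ is connected reductive and $Z$ is central.*

The hypothesis holds, for instance, if $\Gamma\subset GL_n(\mathbf F_q)$ is completely reducible. The irreducible characters of $\Gamma$ are then those of $\mathcal G^F$ which are trivial on $Z$. So they are explicit linear combinations of the almost characters defined in [L, 2.12].

**5.3.** In the next application we use arcs which need not be defined over the ground field. The idea of enclosing tame inertia in an algebraic torus is due to Serre [S], who combined it with Nori's theory for $p$ large in terms of the abelian variety.

(a) *Let $\mathcal A$ be a semistable abelian variety over $\mathbf Q$, of any dimension. Let $p\ge7$ be a prime of good reduction, and let $V=\mathcal A[p]$. The image $\Gamma$ of $\operatorname{Gal}(\bar{\mathbf Q}/\mathbf Q)$ in $GL(V)$ is $\pi(\tilde G(\mathbf F_p))$ for some connected subgroup $G$ of $GL(V)$ and some isogeny $\pi:\tilde G\to G$, both defined over $\mathbf F_p$.*

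We use three known facts.

(i) An element $g$ of an inertia group at a prime other than $p$ satisfies $(g-1)^2=0$ on $V$, see [Gr, IX, 3.5].

(ii) Each composition factor of $V$ under inertia at $p$ is a line over some field $\mathbf F_{p^h}$, on which inertia acts by $\prod_{j=0}^{h-1}\psi_h^{e_jp^j}$. Here $\psi_h$ is a fundamental character of level $h$, and $e_j\in\{0,1\}$. See [R, 3.4.4].

(iii) The different of $\mathbf Q_p(V)/\mathbf Q_p$ has valuation $<1+1/(p-1)$, where $p$ has valuation $1$. See [Fo].

Let $I\subset\Gamma$ be an inertia group at $p$, and let $I'$ be a complement to its wild subgroup. The $I'$-module $V$ is semisimple. Let $h$ now be a common multiple of the levels in (ii), and let $T=\operatorname{Res}_{\mathbf F_{p^h}/\mathbf F_p}\mathbf G_m$.

Composing the norm maps with the products of conjugates in (ii), we obtain a homomorphism $\rho:T\to GL(V)$ over $\mathbf F_p$ with $\rho(T^F)=I'$. Over $\mathbf k$ we have $T=\mathbf G_m^h$, and the weights of $\rho$ lie in $\{0,1\}^h$. So the restriction $f$ of $\rho$ to one factor $\mathbf G_m$ is an arc of height $\le2$. Over that factor, the Lang covering of $T$ is $y^{p^h-1}=x$, which is connected. Hence $M(f)=I'$.

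For $g\in\Gamma$ as in (i), the homomorphism $x\mapsto1+x(g-1)$ has height $\le2$ and monodromy group $\langle g\rangle$.

Apply 0.2(a) to all $\Gamma$-conjugates of these arcs. Their monodromy groups generate a normal subgroup $\Gamma'=\pi(\tilde G^F)$ of $\Gamma$. The extension of $\mathbf Q$ with group $\Gamma/\Gamma'$ is unramified at all finite primes other than $p$. Its inertia group at $p$ is a $p$-group, of order $e$ say. Its different at $p$ therefore has valuation at least $2(e-1)/e$. By (iii) we must have $e=1$. Minkowski's theorem now gives $\Gamma=\Gamma'$, which proves (a).

## 6. Examples

**6.1.** Let $q=5$ and $H=GL_2$. Choose a subgroup $S_4$ of $PGL_2(\mathbf F_5)\cong S_5$. All elements of order $4$ in $S_5$ are conjugate. So each $4$-cycle in $S_4$ is the image of $f_i(2)$ for some $GL_2(\mathbf F_5)$-conjugate $f_i$ of $x\mapsto\operatorname{diag}(x,1)$. These homomorphisms have height $2$. Their rational points generate a group of order dividing $96$.

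The image of $G$ in $PGL_2$ contains $S_4$, which is not metabelian. So it is not contained in a Borel subgroup, and $G\supset SL_2$. By 3.3, for every isogeny $\pi$ the group $\pi(\tilde G^F)$ contains the perfect group $SL_2(\mathbf F_5)$, of order $120$. Thus the theorem fails for $a=2$, $q=a^2+1$.

**6.2.** Let $a>1$ be a power of $p$, and let $q=a^2$. Let $B\subset M_4(\mathbf F_q)$ be spanned by $1$ and the matrix units $E_{12},E_{13},E_{24},E_{34},E_{14}$. The homomorphisms
$$f(x)=1+xE_{12}+x^aE_{13},\qquad f'(y)=1+y^aE_{24}-yE_{34}$$
have height $a$. Their commutator is $1+\beta(x,y)E_{14}$, where $\beta(x,y)=xy^a-x^ay$. Hence $G$ contains the central subgroup $Z=1+\mathbf kE_{14}$.

For $x,y\in\mathbf F_q$ we have $\beta(x,y)^a=-\beta(x,y)$. So the group $\Gamma$ generated by the rational points of $f,f'$ satisfies $|\Gamma\cap Z|\le a$.

Let $\pi:\tilde G\to G$ be any isogeny over $\mathbf F_q$. Its kernel is central, so $\beta:\mathbf A^2\to Z$ lifts to the identity component $\tilde Z$ of $\pi^{-1}(Z)$. The curves $\beta=z$, $z\ne0$, are connected, since their closures in $\mathbf P^2$ are smooth. Hence $\tilde Z\to Z$ has degree $1$, and $\pi(\tilde G^F)$ contains $Z^F$, which has order $a^2$. Thus the theorem fails for $q=a^2$.

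**6.3.** We show that in 0.1(a) the index of $\langle g_1,\dots,g_r\rangle$ in $G(\mathbf F_p)$ can be divisible by $p$, even for $d=1$. Let $r=2p-1$ and
$$B'=\mathbf F_p[N_1,\dots,N_r]/(N_1^2,\dots,N_r^2),\qquad u=\prod_i(1+N_i),\qquad\nu=\sum_iN_i.$$
Identify $B'_{\mathbf k}$ with $V^{\otimes r}$, where $V$ is the natural $SL_2$-module and $N_i$ acts as $E_{12}$ on the $i$-th factor. Then $u$ is the action of $1+E_{12}\in SL_2$, and $\nu$ is the action of $E_{12}\in\mathfrak{sl}_2$.

The composition factor of highest weight $r$ is $\mathrm{St}\otimes V^{(1)}$, the Steinberg module tensored with the Frobenius twist of $V$. It is free of rank $2$ over $\mathbf k[\langle u\rangle]$. The kernel of $\nu$ on it is a plane on which $u$ acts nontrivially. So it contains a $u$-fixed vector which is not killed by $\nu$. By freeness, this vector lifts to a $u$-fixed vector of $V^{\otimes r}$. Hence $\nu\ne0$ in $B=B'/(u-1)$.

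Consider the homomorphism $\mathbf G_a^r\to H$ given by $(x_i)\mapsto\prod_i(1+x_iN_i)$. Reducing modulo the square of the radical of $B$, we see that its kernel lies in the diagonal. The kernel contains $(1,\dots,1)$, but it is not the whole diagonal, since $\nu\ne0$. So the image $G$ has dimension $r$, and $G(\mathbf F_p)$ is elementary abelian of order $p^r$. The elements $g_i=1+N_i$, acting on $B$ by multiplication, generate a subgroup of order at most $p^{r-1}$.
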